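\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{{\hat{\mathbb C}}}
\newcommand{\uD}{\mathbb D}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}

\begin{document}

\begin{center}
{\Large\bf Conformal differentiability and Ward identities\\[1mm] for extended observables}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\noindent Doyon showed that, for point fields on simply connected domains, inserting the stress-energy tensor of conformal field theory (CFT) amounts to taking a derivative with respect to conformal maps. We prove this identity for arbitrary bounded observables of the nested conformal loop ensemble CLE$_\kappa$ that are supported away from the insertion point. Neither differentiability nor the existence of a stress-energy tensor is assumed. The result holds for all $8/3<\kappa<8$ on simply connected domains and on the sphere, and for $\kappa\le4$ on domains of any finite connectivity. Expectations are shown to have conformal derivatives of all orders, bounded in terms of the supremum of the observable. The stress-energy tensor is a limit of explicit local random variables. It has the predicted central charge and satisfies Cardy's boundary condition, and its one-point average is the logarithmic derivative of a relative partition function.

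\tableofcontents

\section{Introduction}

The main theorem of Doyon's paper \cite[Theorem 4.1]{D1} is the {\em extended conformal Ward identity}
\begin{equation}\label{ward}
\bra T(w)X\ket_C-\bra T(w)\ket_C\bra X\ket_C=\Delta_w\bra X\ket_C .
\end{equation}
There, $C$ is the sphere or a simply connected domain, and $X$ is a finite product of point fields. The global holomorphic derivative $\Delta_w$ is the derivative $\p_t$ at $t=0$ when both $\p C$ and $X$ are moved by $z\mapsto z+t/(w-z)$. The proof takes the existence of $T$ and the smoothness of correlation functions from CFT, and uses the fact that there are finitely many moduli.

Three extensions are left open in \cite{D1}. The first, which motivates that work, is to observables of conformal loop ensembles. These have extended supports, hence infinitely many moduli. The second is to multiply connected domains. The third is the one-point formula
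\begin{equation}\label{onept}
\bra T(w)\ket_C=\Delta_w\log Z(C|D),
\end{equation}
which is argued for at a physical level of rigor. In this paper we obtain all three for conformal loop ensembles, without unproved hypotheses.

\subsection{Main idea}

The map $z+t/(w-z)$ changes the complex structure near $w$. The observable $X$ may depend on how loops are connected near $w$, and it has no continuity property. So there is no evident reason for its expectation to be differentiable.

There is one favorable case. If the change of complex structure lies inside a small loop, then the law of everything outside this loop changes by an explicit density. We reduce the problem to this case. A deformation of size $\delta$ can be swept, up to an error smaller than any given power of $\delta$, into $O(\log\delta^{-1})$ discs of radius $\delta^{1/4}$. This can be done in many ways. With overwhelming probability, for at least one of them every disc lies inside a small loop. A partition of unity then shows that high finite differences of the expectation are of high order in $\delta$, which forces smoothness.

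\subsection{The construction}

Let $N$ be an arbitrarily small disc around $w$, and let $U\ni w$ be the largest domain within $N$ that is cut out by a loop. We define $T(w)$ as a principal value of $\frac c{12}\{\phi,w\}$, where $\phi$ is the Riemann map of $U$ and
\[
c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}.
\]
The principal value requires a counterterm, given in (\ref{defT}), which is present even for percolation ($c=0$). The formula makes no reference to $C$.

Our main results are Theorems \ref{thsmooth}, \ref{thmain} and \ref{thcardy}. They give smoothness, the identities (\ref{ward}) and (\ref{onept}), and the transformation law and boundary condition of $T$.

\subsection{Relations with some previous works}

{\bf The stress-energy tensor of CLE.} The closest work is Doyon's \cite{D2}, which builds on the SLE$_{8/3}$ construction of \cite{DRC}. It derives (\ref{ward}) and (\ref{onept}) for $\kappa\le4$ on simply connected regions, conditionally on four hypotheses, conformal differentiability among them. It leaves the value of the central charge unproved. We use different variables to approximate $T$, and need none of those hypotheses.

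{\bf SLE loop measures.} Gordina, Qian and Wang \cite{GQW} and Baverez and Jego \cite{BJ} proved integration by parts formulae for smooth functionals of a single simple loop. Jin, Sun and Wu \cite{JSW} obtained a Ward identity for finitely many such loops. In these results the deformation is conformal near the loops considered, which corresponds to the favorable case above. Our variable (\ref{defT}) is the generator ${\bf L}_{-2}$ of \cite{BJ} applied to a cut-off function. What is new here is the passage to the whole ensemble and to merely bounded observables, whose loops may pass through the singularity.

{\bf Multiply connected domains.} Ward identities involving moduli go back to Eguchi and Ooguri \cite{EO}. They are proved for the free field in \cite{ABK}, and for Liouville theory on compact surfaces in \cite{Oik}. Some input beyond the assumptions of \cite{D1} is needed in this setting. Indeed, mix two distinct theories of equal central charge satisfying (\ref{ward}), with a weight $\lambda$ that depends on the moduli of $C$. Covariance, pole structure and boundary conditions are preserved, but (\ref{ward}) survives only if $\Delta_w\log\frac{\lambda}{1-\lambda}=\bra T(w)\ket_1-\bra T(w)\ket_2$.

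{\bf Tools.} The sweeping combines Schiffer's interior variations with series of simple fractions in the manner of Wolff and Denjoy. The martingale of Appendix \ref{appA} adapts that of \cite{LSW}. Moment bounds for CLE gaskets, related to Lemma \ref{lemgasket}, are found in \cite{MY}.

\subsection{Organization of the paper}

Section \ref{sectloops} defines the measures and observables, and states three properties of the measures. Section \ref{sectdiff} deduces smoothness from these properties. Section \ref{sectward} constructs $T$ and proves the Ward identities, and Section \ref{sectconc} concludes. The three properties are proved in the appendices.

\section{Loop ensembles and their deformations}\label{sectloops}

Fix $\kappa\in(8/3,8)$. For a simply connected domain $U\subsetneq\C$ and $z\in U$, let $\phi:U\to\uD$ be conformal with $\phi(z)=0$. We write $\CR(z,U)=1/|\phi'(z)|$ for the conformal radius and $S_U(z)=\{\phi,z\}$ for the Schwarzian derivative. With $d=\dist(z,\p U)$, the bounds of Koebe and Kraus are
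\begin{equation}\label{koebe}
d\le\CR(z,U)\le4d,\qquad |S_U(z)|\le6/d^2 .
\end{equation}
For a disjoint union $O$ of such domains, $\CR(z,O)$ and $S_O(z)$ refer to the component containing $z$, and $\CR(z,O)=0$ if $z\notin O$. Complements are taken in $\hC$, and $B(z,r)$ is an open disc.

\subsection{Regions and measures}

A {\em region} $C$ is one of the following:
\begin{itemize}
\item the sphere $\hC$, or a simply connected domain $C\subsetneq\C$;
\item if $\kappa\le4$, a domain in $\C$ whose complement is a finite union of disjoint non-degenerate continua.
\end{itemize}
No regularity of $\p C$ is required. Domains containing $\infty$ are reduced to these by a M\"obius map.

In the first case, $Q_C$ is the law of the nested CLE$_\kappa$ $\Gamma$ \cite{Sh,SW,MWW}. It is conformally invariant; for the sphere see \cite{KW,GMQ}. A {\em hole} is a component of the complement of a loop around which that loop has non-zero winding number. The nested ensemble is obtained by putting independent ensembles in the holes of the outermost loops, and iterating.

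In the second case, take a Brownian loop soup in $C$, with intensity $c/2$ times the loop measure of \cite{LW}. Restrict to the event that no cluster separates two components of $C^c$. Each cluster is then also a cluster of the soup in a simply connected subdomain, so its outer boundary is a simple loop \cite{SW}. Keep the outermost of these loops and put an independent nested CLE$_\kappa$ inside each. This defines a conformally invariant measure $Q_C$ of mass $p(C)\le1$. For simply connected $C$ it agrees with the previous definition \cite{SW}, and for annuli its normalization is the ensemble of \cite{SWW}.

We have $p(C)>0$. Indeed, let $\tilde C$ be $C$ with its bounded complementary components $K$ filled in. For each $K$, the corresponding event for the annulus $\tilde C\setminus K$ has positive probability \cite{SWW}. These are decreasing events for the soup in $\tilde C$, and together they imply ours, so Harris' inequality applies.

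In all cases we put $\bra X\ket_C=Q_C[X]/p(C)$, with $p(C)$ the mass of $Q_C$. Weak convergence refers to the Hausdorff distance between collections of loops. Loops are compared uniformly up to reparametrization, in the spherical metric, after mapping $C$ onto a domain bounded by circles.

Let $\ell(C)=\dist(0,\tilde C^c)$ and $\ell(\hC)=0$. Constants, denoted by $L$ or implicit in $O(\cdot)$, may depend on $\kappa$, on the fixed radii and integers at hand, and on an upper bound for $\ell(C)$. They depend on $C$ in no other way.

\subsection{Observables}

Let $N$ be a bounded Jordan domain with $\overline N\subset C$.

\begin{defi}\label{defsupp}
A bounded measurable function $X(\Gamma)$ is {\em supported outside $N$} if it depends only on the loops not contained in $N$, and if $X(\psi\Gamma)=X(\Gamma)$ for every quasiconformal homeomorphism $\psi$ that equals the identity off a compact subset of $N$.
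\end{defi}

Thus $X$ may use the exact shape of all loops outside $N$, and the way in which they are connected through $N$. An example is the indicator that some loop separates two given subsets of $C\setminus N$. We take $X$ real.

A {\em deformation} is a quasiconformal homeomorphism $G$ of $\hC$ that fixes $\infty$ and is conformal off a compact set $K\subset C\cap\C$. We denote by $G^*Q$ the image of $Q_{GC}$ under $\Gamma\mapsto G^{-1}\Gamma$. If $g$ is conformal and near the identity on a neighborhood of $N^c$, we put $g\cdot C=GC$ and $g\cdot X=X\circ G^{-1}$, where $G$ is any quasiconformal extension of $g$. By Definition \ref{defsupp}, the choice of $G$ does not matter.

Among the holes whose closure lies in $N$, consider those that are maximal for inclusion. Let $O_N$ be their union, and let $\Gamma^N$ be $\Gamma$ with the loops meeting $O_N$ erased. Both $O_N$ and any $X$ supported outside $N$ are functions of $\Gamma^N$. Given $\Gamma^N$, the maximal holes contain independent nested ensembles.

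\subsection{The anomaly}

Let ${\cal B}_D(K,K')$ be the mass of Brownian loops in $D$ that meet both $K$ and $K'$. Let $\Lambda^*(K,K')$ be its renormalized version on the sphere \cite{FL}. It is finite and M\"obius invariant for disjoint non-polar compact sets. Moreover, $\Lambda^*(K,O^c)-\Lambda^*(K,D^c)={\cal B}_D(K,O^c)$ when $K\subset O\subset D$.

For $G$ conformal off a non-polar compact subset $K$ of an open set $O$, define
\[
\Lambda_O(G)=\tfrac12\big[\Lambda^*(K,O^c)-\Lambda^*(GK,GO^c)\big],\qquad\Lambda_\hC(G)=0 .
\]
This is independent of $K$, by conformal invariance of the loop measure on $K^c$. We have
\begin{align}
\Lambda_O(G'\circ G)&=\Lambda_{GO}(G')+\Lambda_O(G),\label{cocycle}\\
\Lambda_O(G)-\Lambda_D(G)&=\tfrac12\big[{\cal B}_D(K,O^c)-{\cal B}_{GD}(GK,GO^c)\big].\label{diff}
\end{align}

Let $O$ be a disjoint union of simply connected domains, and let the dilatations of $G_t$ form a $C^1$ path in $L^\infty(K)$. Then
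\begin{equation}\label{var}
\p_t\Lambda_O(G_t)=-\frac1{6\pi}\re\int S_{G_tO}\;\bar\p\big(\dot G_t\circ G_t^{-1}\big)\,d^2z .
\end{equation}
For a Jordan domain the derivative is computed in \cite[Proposition 3.1]{GQW}. It applies along every $C^1$ path because, for analytic boundaries, $24\Lambda_O$ is the change of the Loewner energy of $\p O$, a smooth function of the dilatation (see \cite[Section 3]{GQW} and \cite{TT}). The integrated formula passes to any simply connected domain by exhaustion. For several components, (\ref{cocycle}) gives the partial derivative with respect to the dilatation in each, and these partial derivatives are continuous.

\subsection{Three properties of the measures}

\begin{propo}\label{propsurg}
Let $G$ be a deformation conformal off a finite union of continua $K\subset N$. Then, as measures for $\Gamma^N$,
\[
e^{c\Lambda_C(G)}\,G^*Q=e^{c\Lambda_{O_N}(G)}\,Q_C\qquad\text{on the event }\{K\subset O_N\}.
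\]
\end{propo}

\begin{propo}\label{propporo}
There is $\beta=\beta(\kappa)>0$ such that, for any disjoint discs $B(z_i,\rho)\subset N$, $i=1,\ldots,M$, and all $r>0$,
\[
Q_C\big(\dist(z_i,O_N^c)\le r\text{ for all }i\big)\le L\,r^{\beta M}.
\]
Here $L$ depends only on $\kappa,M,\rho$ and on upper bounds for $\ell(C)$ and $|z_i|$.
\end{propo}

\begin{propo}\label{propcont}
Let $G_n,G$ be deformations conformal off a fixed closed disc in $C$. Suppose that $G_n\to G$ pointwise and that the dilatations converge in $L^\infty$. Then $\Lambda_C(G_n)\to\Lambda_C(G)$, and $G_n^*Q\to G^*Q$ weakly. Weak convergence also holds if $\Gamma^N$ is kept fixed and each maximal hole $U$ is filled with the preimage under $G_n$ of an independent ensemble in $G_nU$.
\end{propo}

\section{Conformal differentiability}\label{sectdiff}

In this section $w=0$ and $B(0,b)\subset N$, with $b>1$. Let $\tt H$ be the space of bounded holomorphic functions on $|z|>1$, with the supremum norm. An {\em extension} of a small $h\in\tt H$ is a deformation $G$ with $G(0)=0$ that equals $\id+h$ off a compact subset of $N$. One example is $\id+\zeta h$, with $\zeta$ a fixed radial cut-off.

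Let $X$ be supported outside $N$, with $|X|\le1$. Let $y:\mathbb R\to[0,1]$ be smooth with all derivatives bounded, and put $Y(O)=y(\log\CR(0,O))$. We study
\begin{equation}\label{defPhi}
\Phi(h)=e^{c\Lambda_C(G)}\;G^*Q\big[X\,Y(GO_N)\big].
\end{equation}
This does not depend on the extension $G$, because $GC$, $GN$, $X\circ G^{-1}$ and $\Lambda_C(G)$ do not, and $GO_N(\Gamma)=O_{GN}(G\Gamma)$. The factor $Y$ will be needed to construct $T$.

\subsection{Variations of Riemann maps}

Let $e_r(z)=1/z$ for $|z|\ge r$ and $e_r(z)=\bar z/r^2$ for $|z|\le r$. Its Lipschitz constant is $r^{-2}$.

\begin{lemma}\label{lemriem}
Let $G_t=\id+tu$, with $\Lip u\le\lambda$ and $t$ real, $|t|\le1/(20\lambda)$.
\begin{itemize}
\item[(a)] Let $U\subsetneq\C$ be simply connected, $z\in U$ and $d=\dist(z,\p U)$. If $|u(z)|\le\lambda d$, then with universal constants,
\[
|\p_t^n\log\CR(z,G_tU)|\le L_n\lambda^n\ \ (n\ge1),\qquad
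|\p_t^nS_{G_tU}(z)|\le L_n\lambda^nd^{-2}\ \ (n\ge0).
\]
\item[(b)] Let $u$ be a constant plus a finite sum $\sum_la_le_{r_l}(z-w_l)$, with $\sum_l|a_l|r_l^{-2}\le\lambda$. Let $O$ be a disjoint union of simply connected domains that contains every $B(w_l,2r_l)$. Then $|\p_t^n\Lambda_O(G_t)|\le L_n\lambda^n$ for $n\ge1$.
\item[(c)] Let $b'<b$. If $u(0)=0$, $\id+u$ is conformal on $|z|>b'$, and $\lambda$ is small in terms of $b/b'$, then $|\Lambda_C(\id+u)|\le L$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Multiply $u$ by a cut-off that is $0$ on $B(z,d/2)$ and $1$ off $B(z,d)$. This leaves $G_tU$ unchanged and gives $\Lip u\le5\lambda$. For complex $|t|<1/(10\lambda)$, the map $G_t$ is now $2$-bi-Lipschitz and is the identity on $B(z,d/2)$.

Let $\mu_t$ be the dilatation of $G_t\circ\phi^{-1}$ on $\uD$, and extend it outside $\uD$ by the reflection of $\mu_{\bar t}$. The solution $W_t$ of the Beltrami equation that fixes $0,1,\infty$ is holomorphic in $t$ \cite{AB}. The map $\phi_t=W_t\circ\phi\circ G_t^{-1}$ is conformal from $G_tU$ onto $W_t\uD$, and $W_t\uD=\uD$ for real $t$.

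On $B(z,d/2)$ we have $\phi_t=W_t\circ\phi$, which is holomorphic in $t$. Hence $\{\phi_t,z\}$ is holomorphic in $t$, and it is bounded by $24/d^2$ by Kraus' bound. Also $|\phi_t'(z)|=\CR(0,W_t\uD)/\CR(z,G_tU)$ is comparable to $1/d$, so $\log(d|\phi_t'(z)|)$ is a bounded harmonic function of $t$. Cauchy estimates give (a).

(b) Since $du\wedge dG_t=du\wedge dz$, a change of variables turns (\ref{var}) into
\begin{equation}\label{var2}
\p_t\Lambda_O(G_t)=-\frac1{6\pi}\re\int S_{G_tO}(G_tz)\,\bar\p u(z)\,d^2z .
\end{equation}
Here $\bar\p u=\sum_la_lr_l^{-2}{\bf 1}_{B(w_l,r_l)}$. At each $z\in B(w_l,r_l)$, apply (a) to $u-u(z)$, with $d\ge r_l$.

(c) We may assume $C\ne\hC$. By (\ref{var2}) and (\ref{koebe}), $\Lambda_{B(0,b)}(\id+u)$ is bounded. By (\ref{diff}), it remains to bound the mass of loops in $\tilde C$, or in its image, that cross a fixed annulus. Map that domain onto $\uD$, fixing $0$. By Koebe's theorems these loops then have diameter bounded below, and such loops have finite mass in $\uD$.
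\end{proof}

\subsection{Sweeping a deformation into small discs}

Let $h$ be holomorphic and bounded by $\ep$ on $|z|>R$. Let $a>0$, and let $w_1,\ldots,w_m$ be equally spaced on a circle $|z|=R'\ge Re^a$. Then
\begin{equation}\label{trap}
\Big|h(z)-\frac1m\sum_lh(w_l)\frac z{z-w_l}\Big|\le\frac{2\ep}{(1-e^{-a})(e^{am}-1)}\qquad(|z|\ge R'e^{2a}).
\end{equation}
Indeed, $v\mapsto h(v)z/(z-v)$ has mean $h(z)$ on the circle, and is bounded by $\ep/(1-e^{-a})$ on $e^{-a}<|v|/R'<e^a$. Its mean over the $w_l$ differs from $h(z)$ by the Laurent terms of index $\pm m,\pm2m,\ldots$, to which we apply Cauchy's estimate.

For $r<R'$ we define the {\em swept field}
\begin{equation}\label{swept}
u(z)=\frac1m\sum_lh(w_l)\big(1+w_l\,e_r(z-w_l)\big).
\end{equation}
Off the discs $B(w_l,r)$ it is the rational function in (\ref{trap}); in particular $u(0)=0$. It has the form required in Lemma \ref{lemriem}(b) with $\lambda=2R'\ep/r^2$, and $|u|\le\lambda r$.

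Repeated sweeping gives a first, rough estimate.

\begin{lemma}\label{lemholder}
There is $\alpha=\alpha(\kappa)>0$ such that every small enough $h\in\tt H$ has an extension $H$ with $\Lip(H-\id)\le L\|h\|^\alpha$ and
\[
\big|e^{c\Lambda_C(H)}H^*Q[F]-Q_C[F]\big|\le L\|h\|^\alpha
\]
for all measurable functions $F$ of $\Gamma^N$ with $|F|\le1$.
\end{lemma}

\begin{proof}
Choose $1=R_0<R_1<\cdots\to\sqrt b$, with $\log(R_{n+1}/R_n)=3a_n$ proportional to $(n+1)^{-2}$. Put $\ep_n=2^{-n}\|h\|$ and $h_0=h$. Given $h_n$ bounded by $\ep_n$ on $|z|>R_n$, apply (\ref{trap}) with $m_n=O((n+1)^3)$ points $w_{nl}$ on the circle of radius $R_ne^{a_n}$. This leaves a remainder $h_{n+1}$ bounded by $\ep_{n+1}$ on $|z|>R_{n+1}$. Let $u_n$ be the swept field of $h_n$, with $r_n=\ep_n^{1/3}$.

The parameters $\lambda$ of the $u_n$ add up to some $\lambda_*=O(\|h\|^{1/3})$. Thus $H_n=\id+\sum_{j\le n}u_j$ converges in the Lipschitz norm to an extension $H$ of $h$.

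Let $\cal E$ be the event that all the discs $B(w_{jl},2r_j)$, $j\ge0$, lie in $O_N$. We apply Proposition \ref{propporo} with $M=1$, in $C$ and in $H_nC$. Since $H_n$ is $2$-bi-Lipschitz, ${\cal E}^c$ has mass $O(\sum_jm_jr_j^\beta)=O(\|h\|^{\beta/3})$ under both $Q_C$ and $H_n^*Q$. By Lemma \ref{lemriem}, $\Lambda_C(H_n)$ is bounded, and $|c\Lambda_{O_N}(H_n)|\le L\lambda_*$ on $\cal E$.

Define a measure $Q_n'$ by sampling $\Gamma^N$ from $e^{-L\lambda_*}{\bf 1}_{\cal E}Q_C$ and filling each maximal hole $U$ with the preimage of an ensemble in $H_nU$. By Proposition \ref{propsurg},
\[
e^{c\Lambda_C(H_n)}H_n^*Q-Q_n'
\]
is a positive measure of mass $O(\|h\|^\alpha)$, where $\alpha=\min(1,\beta)/3$. By Proposition \ref{propcont}, the same holds with $H$ in place of $H_n$. Taking the marginal of $\Gamma^N$ proves the lemma.
\end{proof}

\subsection{Derivatives of all orders}

\begin{theorem}\label{thsmooth}
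The function $\Phi$ is infinitely Fr\'echet differentiable, over the reals, on a ball around $0$ in $\tt H$ whose radius depends only on $b$. Each derivative is bounded there in terms of its order, $\kappa$, $b$, an upper bound for $\ell(C)$, and the bounds on the derivatives of $y$.
\end{theorem}

\begin{proof}
The main point is that, for every $k\ge1$,
\begin{equation}\label{findiff}
\Big|\sum_{t=0}^{3k}(-1)^t\binom{3k}t\Phi(th)\Big|\le L_k\,\delta^k,\qquad\delta=\|h\| .
\end{equation}
Since $\Phi$ is bounded by Lemma \ref{lemriem}(c), we may assume $\delta$ small in terms of $k$. Below, $t\in[0,3k]$.

{\em First step: a partition of unity.} Fix $M>4k/\beta$ and radii $1<R_1<\cdots<R_M<b_1<b_2<b_3<b$. Put $r=\delta^{1/4}$ and $m=\lceil A\log\delta^{-1}\rceil$. Let $u_j$ be the swept field of $h$ with $m$ points $w_{jl}$ on the circle of radius $R_j$. Its parameter may be taken to be $\lambda=2b\delta^{1/2}$. By (\ref{trap}), we can fix $A$ so large that
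\begin{equation}\label{resid}
|h-u_j|\le\delta^{(k+1)/\alpha}\qquad\text{on }|z|>b_1 .
\end{equation}

Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\[
\chi_j(O)=\prod_l\vartheta\Big(\log\frac{\CR(w_{jl},O)}{100\,r}\Big),\qquad Y_j=Y\chi_j\prod_{i<j}(1-\chi_i).
\]
Let $\Phi_j(t)$ be $\Phi(th)$ with $Y$ replaced by $Y_j$. The difference $Y-\sum_jY_j$ vanishes unless each of the $M$ circles carries a point $w_{jl}$ of conformal radius at most $100\,e\,r$. Hence Proposition \ref{propporo}, applied in the deformed region, gives
\begin{equation}\label{partition}
\Phi(th)=\sum_j\Phi_j(t)+O(m^Mr^{\beta M})=\sum_j\Phi_j(t)+O(\delta^k).
\end{equation}

We shall need the following bound. If $u(0)=0$, $\Lip u\le\lambda'$ and $|u|\le\lambda'r$ at all the $w_{il}$, then for $O\ni0$ and $|s|\le1/(20\lambda')$,
\begin{equation}\label{cutoff}
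\big|\p_s^nY_j\big((\id+su)O\big)\big|\le L_n(m\lambda')^n .
\end{equation}
Indeed, a factor $\vartheta$ whose point is within $r$ of $O^c$ vanishes for all such $s$. Lemma \ref{lemriem}(a) applies to the other factors and to $Y$.

{\em Second step: removing the remainder.} Fix $j$ and let $G_t=\id+tu_j$. Outside $N$ we have
\[
\id+th=(\id+\tilde h)\circ G_t,\qquad\tilde h=t\,(h-u_j)\circ G_t^{-1}.
\]
The function $\tilde h$ is holomorphic on $|z|>b_2$, where it is $O(\delta^{(k+1)/\alpha})$ by (\ref{resid}). After rescaling, apply Lemma \ref{lemholder} to $\tilde h$, with the region $G_tC$ and the domain $G_tN\supset B(0,b_3)$. We obtain $H$ with $\Lip(H-\id)=O(\delta^{k+1})$ such that $H\circ G_t$ is an extension of $th$.

We compute $\Phi_j(t)$ with this extension. By (\ref{cocycle}) and Lemmas \ref{lemriem}(c) and \ref{lemholder},
\[
\Phi_j(t)=e^{c\Lambda_C(G_t)}G_t^*Q\big[X\,Y_j(HG_tO_N)\big]+O(\delta^{k+1}).
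\]
By (\ref{cutoff}) with $u=H-\id$, dropping $H$ costs $O(m\delta^{k+1}/r)=O(\delta^k)$.

{\em Third step: passing to a fixed measure.} We have $|G_t-\id|\le r$. So $Y_j(G_tO_N)$ vanishes outside the event ${\cal E}_j$ that $B(w_{jl},2r)\subset O_N$ for all $l$. Proposition \ref{propsurg} now gives
\[
\Phi_j(t)=Q_C\Big[X\,{\bf 1}_{{\cal E}_j}\,e^{c\Lambda_{O_N}(G_t)}\,Y_j(G_tO_N)\Big]+O(\delta^k).
\]
Neither the measure nor $X{\bf 1}_{{\cal E}_j}$ depends on $t$. By Lemma \ref{lemriem}(b) and (\ref{cutoff}), the $t$-derivative of order $3k$ of the integrand is $O((m\lambda)^{3k})=O(\delta^k)$. Together with (\ref{partition}), this proves (\ref{findiff}).

{\em Fourth step: conclusion.} Let $h_0$ be small in terms of $b$, and let $G_0=\id+\zeta h_0$. Outside $N$,
\[
\id+h_0+th=\big(\id+t\,h\circ(\id+h_0)^{-1}\big)\circ G_0 .
\]
The function $h\circ(\id+h_0)^{-1}$ is holomorphic and bounded by $\|h\|$ on $|z|>b^{1/2}$, and $G_0N\supset B(0,b^{3/4})$. We apply (\ref{findiff}) in $G_0C$ and use (\ref{cocycle}). This gives (\ref{findiff}) with $\Phi(h_0+th)$ in place of $\Phi(th)$, uniformly in $h_0$. In the same way, Lemmas \ref{lemholder} and \ref{lemriem}(a) show that $\Phi$ is continuous at $h_0$.

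We now use the finite-difference characterization of the H\"older--Zygmund classes \cite{Tr}. A bounded continuous function on a ball of $\mathbb R^n$, whose differences of order $3k$ and step $h$ are $O(|h|^k)$, is of class $C^{k-1}$. On a smaller ball, its derivatives are bounded in terms of the constants involved. Thus $\Phi$ is smooth on finite-dimensional affine subspaces, and its derivatives along lines are uniformly bounded. By polarization, its multilinear derivatives are bounded. Taylor's formula then gives Fr\'echet smoothness.
\end{proof}

\section{Applications to CFT}\label{sectward}

\subsection{The stress-energy tensor and the relative partition function}

Let $N$ be a disc centered at $w$, with $\overline N\subset C$. Let $U$ be the component of $O_N$ containing $w$, which exists almost surely by Proposition \ref{propporo}. Let $\phi:U\to\uD$ be conformal with $\phi(w)=0$. With $\vartheta$ as above and $s=\log(\CR(w,U)/r)$, define
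\begin{equation}\label{defT}
T_r(w)=\frac c{12}\{\phi,w\}\,\vartheta(s)+\left[\frac18\Big(\frac{\phi''(w)}{\phi'(w)}\Big)^2-\frac13\frac{\phi'''(w)}{\phi'(w)}\right]\vartheta'(s).
\end{equation}
This random variable is $O(r^{-2})$, and is determined by the loops that meet $N$.

For a Jordan domain $D\ni w$ with $\overline D\subset C$, define the {\em relative partition function}
\[
Z(C|D)=p(C)\,\exp\Big(-\frac c2\Lambda^*(\overline D,C^c)\Big),\qquad Z(\hC|D)=1 .
\]
To compare with \cite{D1}, think of $Z_C$ as $p(C)$ times the exponential of $c/2$ times the divergent mass of all Brownian loops in $C$. Then $Z(C|D)$ is formally $Z_CZ_{\hC\setminus\overline D}/Z_{C\setminus\overline D}$, up to a factor that is invariant under maps conformal outside $D$.

\subsection{Extended conformal Ward identities and one-point average}

Let $\hC_w$ be the complement of a closed disc in $N$ centered at $w$. We recall the notions of \cite{D1}. A function $f$ is {\em $\hC_w$-differentiable} if it has a derivative along every family $g_\eta=\id+\eta v+o(\eta)$, where the expansion holds compactly on $\hC_w$, and if this derivative is a continuous linear functional of the vector field $v$. For M\"obius invariant $f$, the functional is $2\re\oint\frac{dz}{2\pi i}\,v(z)\Delta_zf$, taken clockwise around the disc. This defines the {\em global holomorphic derivative} $\Delta_zf$, which is holomorphic on the disc \cite[Theorem 3.1]{D1}. In particular, $\Delta_wf$ is the Wirtinger derivative $\p_t$ at $t=0$ along $z+t/(w-z)$.

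\begin{theorem}\label{thmain}
Let $\kappa\in(8/3,8)$, let $C$ be a region, and let $X$ be any bounded observable supported outside $N$.
\begin{itemize}
\item[A.] The functions $\bra g\cdot X\ket_{g\cdot C}$ and $Z(g\cdot C|g\cdot N)$ of $g$ are $\hC_w$-differentiable at the identity, and their global holomorphic derivatives exist. With $g=\id+h$, they are smooth functions of small bounded holomorphic $h$ on $\hC_w$. Each derivative of the first is bounded by $\sup|X|$ times a constant independent of $X$.
\item[B.] The limit $\bra T(w)X\ket_C:=\lim_{r\to0}\bra T_r(w)X\ket_C$ exists, does not depend on $N$ or $\vartheta$, and satisfies
\[
\bra T(w)X\ket_C-\bra T(w)\ket_C\bra X\ket_C=\Delta_w\bra X\ket_C .
\]
\item[C.] For every $D$ as above, $\bra T(w)\ket_C=\Delta_w\log Z(C|D)$.
\end{itemize}
\end{theorem}

\begin{proof}
Translate and scale so that $w=0$, $N=B(0,b)$ with $b>1$, and $\hC_w\supset\{|z|\ge1\}$. Let $\Phi_X$ be (\ref{defPhi}) with $y=1$. Then
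\begin{equation}\label{ratios}
\bra g\cdot X\ket_{g\cdot C}=\frac{\Phi_X(h)}{\Phi_1(h)},\qquad\frac{Z(g\cdot C|g\cdot D)}{Z(C|D)}=\frac{\Phi_1(h)}{\Phi_1(0)},
\end{equation}
the latter for any $D$ outside which $g$ is conformal. Also $\Phi_1(0)=p(C)>0$. So Theorem \ref{thsmooth} gives the smoothness and the bounds in A.

Both functions are M\"obius invariant. A family $g_\eta$ as above can be composed with M\"obius maps so that it equals $z+O(1/z)$ at infinity. It then takes the form $\id+\eta h+o(\eta)$ in $\tt H$, where $h$ depends linearly and continuously on $v$. This proves A.

Now let $\Phi^r$ be (\ref{defPhi}) with $y(x)=\vartheta(x-\log r)$. By Proposition \ref{propporo}, $\Phi^r-\Phi_X=O(r^\beta)$ near $0$. The bounds on $y$ do not depend on $r$, so the second derivatives of $\Phi^r-\Phi_X$ are bounded uniformly in $r$. Taylor's formula with step $r^{\beta/2}$ gives
\begin{equation}\label{conv}
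\p_t\Phi^r(-t/z)\big|_{t=0}=\p_t\Phi_X(-t/z)\big|_{t=0}+O(r^{\beta/2}).
\end{equation}

To compute the left-hand side, fix $r$ and use the extension $G_t=\id-t\,e_{r/100}$, for small complex $t$. The factor $Y(G_tO_N)$ vanishes unless $B(0,r/50)\subset U$. Hence, by Proposition \ref{propsurg},
\[
\Phi^r(-t/z)=Q_C\Big[X\,e^{c\Lambda_U(G_t)}\,\vartheta\big(\log(\CR(0,G_tU)/r)\big)\Big].
\]
Lemma \ref{lemriem} allows us to differentiate under $Q_C$. By (\ref{var2}) and the mean value property, $\p_t\Lambda_U(G_t)|_{t=0}=S_U(0)/12$.

Schiffer's variational formula says that moving $\p U$ by a vector field $v$, holomorphic near $\p U$, changes $\log\CR(0,U)$ to first order by $\re\oint\frac{dz}{2\pi i}\,v\,(\phi'/\phi)^2$, with a counterclockwise contour near $\p U$. Write $\phi=\phi'(0)(z+b_2z^2+b_3z^3+\cdots)$. The constant term of $(\phi'/\phi)^2$ is $4b_3-b_2^2$. Therefore
\[
\p_t\log\CR(0,G_tU)\big|_{t=0}=\tfrac12b_2^2-2b_3,
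\]
which is the square bracket in (\ref{defT}).

So the left-hand side of (\ref{conv}) is $Q_C[X\,T_r(0)]$. With (\ref{ratios}), we find
\[
\bra T_r(w)X\ket_C=\Delta_w\bra X\ket_C+\bra X\ket_C\,\Delta_w\log Z(C|D)+O(r^{\beta/2}/p(C)).
\]
The case $X=1$ gives C, and B follows.
\end{proof}

For instance, let $C=\hC$, and let $X$ depend only on how the loops separate points $z_1,\ldots,z_n$. A rational $h$ can take arbitrary values at these points. Hence $\bra X\ket_\hC$ is smooth in the $z_j$, and B becomes the familiar identity $\bra T(w)X\ket_\hC=\sum_j(w-z_j)^{-1}\p_{z_j}\bra X\ket_\hC$.

\subsection{Transformation law and boundary conditions}

The following properties of $T$ are inputs in \cite{D1}. Here they are consequences.

\begin{theorem}\label{thcardy}
In the setting of Theorem \ref{thmain}, $\bra T(w)X\ket_C$ is holomorphic in $w$. Moreover:
\begin{itemize}
\item[A.] For every conformal map $g$ of $C$ onto a region, with $g(w)\ne\infty$,
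\[
\bra T(w)X\ket_C=g'(w)^2\bra T(g(w))\,g\cdot X\ket_{gC}+\frac c{12}\{g,w\}\bra X\ket_C .
\]
\item[B.] Let $\{a<|z|<1\}\subset C\subset\uD$. Let $X$ satisfy Definition \ref{defsupp} with $N$ replaced by $\{a<|z|\le1\}$, for homeomorphisms of $\overline\uD$. Then $z^2\bra T(z)X\ket_C$ extends holomorphically to $a<|z|<1/a$, and is real on the unit circle.
\end{itemize}
\end{theorem}

By A, part B is Cardy's condition $T=\bar T$, and it applies to every boundary component.

\begin{proof}
Holomorphy is that of $\Delta_w$. By Stokes' formula, a small dilatation $\mu$ supported near $w$ changes a differentiable, M\"obius invariant function $f$ to first order by
\begin{equation}\label{beltrami}
-\frac2\pi\re\int\mu(z)\,\Delta_zf\;d^2z .
\end{equation}
In particular, (\ref{var}) says that $\Delta_z\Lambda_N=S_N(z)/12$.

On the sphere, A is M\"obius invariance. Otherwise, the quantities $\bra G\cdot X\ket_{GC}$, $p(GC)$ and $\Lambda_C(G)-\Lambda_N(G)$ are unchanged when $C,N,X$ and the dilatation of $G$ are all transported by $g$. For the last one this follows from (\ref{diff}). By (\ref{beltrami}), both $\Delta_z\bra X\ket_C$ and $\bra T(z)\ket_C-\frac c{12}S_N(z)$ therefore transform as quadratic differentials. The chain rule for $S_N$ gives A.

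For B, let $K$ be a closed round annulus in $a<|z|<1$. For a deformation $G$ with small dilatation $\mu\in L^\infty(K)$, put
\[
F(\mu)=e^{c(\Lambda_C(G)-\Lambda_\uD(G))}\,G^*Q[X].
\]
Cut $K$ into finitely many small pieces, and write $\mu=\sum\mu_i$ accordingly. By Theorem \ref{thsmooth}, (\ref{cocycle}) and \cite{AB}, $F$ is $C^2$ in each $\mu_i$, with bounds uniform in the others. So $F$ is Lipschitz, and Taylor's formula shows that its partial derivatives are jointly continuous. Hence $F$ is $C^1$. Since $S_\uD=0$, its differential at $0$ is (\ref{beltrami}) with $\Delta_zf$ replaced by $q(z)=p(C)\bra T(z)X\ket_C$.

Let $v=iz(\omega z^{-n}+\bar\omega z^n)$, with $\omega\in\C$; this field is tangent to the unit circle. Let $\zeta$ be a smooth radial cut-off that rises from $0$ to $1$ in the interior of $K$. The flow of $\zeta v$ preserves $\uD$, $C$ and $X$. It fixes everything up to the inner circle of $K$, so it also preserves ${\cal B}_\uD(K,C^c)$. Thus $F$ is constant on the dilatations of this flow.

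It follows that $\re\int q\,\bar\p(\zeta v)\,d^2z=0$, that is, $\re\oint\frac{dz}{2\pi i}\,qv=0$. Writing $z^2q=\sum q_nz^n$, this says $q_{-n}=\bar q_n$ for all $n$, which is B.
\end{proof}

\section{Conclusions}\label{sectconc}

For conformal loop ensembles, the identification of the stress-energy tensor with a conformal derivative needs no regularity assumption on the observable or on the boundary, and in the dilute regime it holds in any finite connectivity. The proof of smoothness uses only the nesting structure and Propositions \ref{propsurg}--\ref{propcont}.

Several questions remain. We have not proved that the dependence on conformal maps is real analytic, nor identified higher derivatives with multiple insertions of $T$. We have not treated multiply connected domains for $\kappa>4$. Finally, we have not shown that the approximation of $T$ by elliptical loops proposed in \cite{D2} converges to the same limit as (\ref{defT}).

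\appendix

\section{Deformations inside holes}\label{appA}

We prove Proposition \ref{propsurg}. We may fill in the bounded complementary components of $K$. By the measurable Riemann mapping theorem, $G$ is a composition of maps, each with dilatation on the image of one component of $K$. By (\ref{cocycle}), we may thus assume that $K$ is a single continuum.

For a hole $U$, let $\Gamma_U$ be $\Gamma$ with the loops meeting $U$ erased. Whether $U$ is maximal in $N$ is determined by $(U,\Gamma_U)$. If it is, and $K\subset U$, then $\Gamma^N$ is a function of this pair and $\Lambda_{O_N}(G)=\Lambda_U(G)$. So it suffices to show that, for measurable $F\ge0$,
\begin{equation}\label{palm}
e^{c\Lambda_C(G)}\,G^*Q\Big[\sum_{U\supset K}F(U,\Gamma_U)\Big]=Q_C\Big[\sum_{U\supset K}e^{c\Lambda_U(G)}F(U,\Gamma_U)\Big].
\end{equation}
For $C\ne\hC$ it is enough to treat first-generation holes. Indeed, applying that case again inside each hole, the factors $e^{c\Lambda}$ telescope.

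\medskip
{\bf The case $\kappa\le4$.} We use three known facts.
\begin{enumerate}
\item The SLE$_\kappa$ loop measure $\nu$ is such that the measures
\[
\nu_D(d\eta)={\bf 1}_{\eta\subset D}\,e^{\frac c2\Lambda^*(\eta,D^c)}\nu(d\eta)
\]
are carried to one another by conformal maps between domains $D\subset\hC$ \cite{Z}.
\item For simply connected $D$, the intensity of outer boundaries of loop-soup clusters is $\nu_D$, once $\nu$ is suitably normalized. Indeed, this intensity is conformally invariant and obeys the same restriction rule, and such a family is unique up to a constant \cite{BJ,CG}; see also \cite{KW}.
\item Given such an outer boundary, the soup loops outside it form a soup in the remaining domain \cite{KW,QW}.
\end{enumerate}

Facts 2 and 3 extend to non-separating clusters in any region $C\ne\hC$. To see this, consider boundaries $\eta$ in a simply connected $D\subset C$. A cluster of the soup in $D$ remains a cluster in $C$ exactly when none of the additional, independent loops meets $\eta$. This has probability $\exp(-\frac c2{\cal B}_C(\eta,D^c))=d\nu_C/d\nu_D$.

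Let $U$ be the inside of $\eta$. The cluster is outermost, and no cluster separates $C^c$, exactly when no cluster in $C\setminus\overline U$ separates the complement of that domain. Hence, summing over first-generation holes,
\[
Q_C\Big[\sum_UF(U,\Gamma_U)\Big]=\int_{\overline U\subset C}\nu_C(d\eta)\;Q_{C\setminus\overline U}\big[F(U,\{\eta\}\cup\Gamma)\big].
\]
If $K\subset U$, then $G$ is conformal on $C\setminus\overline U$, so it preserves the last factor. It also carries $\nu_{C\setminus K}$ to $\nu_{G(C\setminus K)}$, and $\nu_C=\exp(-\frac c2{\cal B}_C(K,U^c))\,\nu_{C\setminus K}$ on the loops considered. Now (\ref{diff}) gives (\ref{palm}).

\medskip
{\bf The case $\kappa>4$.} By conformal invariance, we may assume that $C=\uD$, that $0\in K$, and that $G$ is a self-map of $\uD$ fixing $0$. The difference $\Lambda_U-\Lambda_C$ is then given by (\ref{diff}).

We recall the exploration tree \cite{Sh,SSW,MSW}. Write ${\rm ct}(x)=\cot(x/2)$. The branch $\gamma$ towards $0$ is a radial Loewner chain whose driving angle $x$ and force point $o$ satisfy
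\begin{equation}\label{sde}
dx=\sqrt\kappa\,dB+\tfrac{\kappa-6}2\,{\rm ct}(\theta)\,dt,\qquad do=-{\rm ct}(\theta)\,dt,\qquad\theta=x-o\ge0,
\end{equation}
with $\theta_0=0$. Near $0$, $\theta$ behaves as a reflected Bessel process of dimension $3-8/\kappa\in(1,2)$. So the drifts are integrable, and the solution is unique in law. At the time $\tau$ when $\theta$ reaches $2\pi$, the remaining domain is the first-generation hole $U\ni0$. Given $\gamma[0,\tau]$, the configuration $\Gamma_U$ is completed by a conformally invariant procedure in the other complementary components. When $K\subset U$, the map $G$ is conformal on those components. It therefore suffices to find the density of $\gamma[0,\tau]$.

Let $g_t$ and $\tilde g_t$ be the Loewner maps of $\gamma$ and $G\gamma$. Let $\psi=\psi_t$ be the circle diffeomorphism induced by $\tilde g_t\circ G\circ g_t^{-1}$, in angular coordinates. Until $\gamma$ reaches $K$,
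\[
\p_t\psi(z)=\psi'(x)^2\,{\rm ct}(\psi(z)-\psi(x))-\psi'(z)\,{\rm ct}(z-x).
\]
At $z=x$ this gives $\p_t\psi=-3\psi''$ and $\p_t\psi'=\frac{\psi''^2}{2\psi'}-\frac43\psi'''+\frac16(\psi'-\psi'^3)$. Put $h_\kappa=(6-\kappa)/(2\kappa)$ and $\tilde\theta=\psi(x)-\psi(o)$, and define
\[
\sigma_t=\{\psi,x\}+\tfrac12\big(\psi'(x)^2-1\big),\qquad
{\cal M}_t=\left[\frac{\psi'(x)\psi'(o)\sin^2(\theta/2)}{\sin^2(\tilde\theta/2)}\right]^{h_\kappa}e^{-\frac c6\int_0^t\sigma_sds}.
\]
The square bracket is smooth and positive, and equals $1$ at $\theta=0$ and $\theta=2\pi$.

In It\^o's formula, the factor $\psi'(x)^{h_\kappa}$ contributes the relative drift $\frac c6\{\psi,x\}-\frac{h_\kappa}6(\psi'(x)^2-1)$, and the remaining terms add up to $\frac{h_\kappa(\kappa-2)}4(\psi'(x)^2-1)$. Since $c=h_\kappa(3\kappa-8)$, the sum is $\frac c6\sigma_t$. So $\cal M$ is a local martingale.

Stop at $\tau$, or when $\gamma$ comes within $\ep$ of $K$. Then the time is bounded, and $\psi$ extends univalently to a fixed neighborhood of the circle, so $\cal M$ is bounded. After weighting by $\cal M$, the drift of $x$ becomes $\kappa h_\kappa\psi''/\psi'+\frac{\kappa-6}2\psi'\,{\rm ct}(\tilde\theta)$. Hence $(\psi(x),\psi(o))$ solves (\ref{sde}) in the time $\int\psi'(x)^2dt$. Letting $\ep\to0$, the required density on $\{K\subset U\}$ is ${\cal M}_\tau=\exp(-\frac c6\int_0^\tau\sigma_tdt)$.

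Finally, ${\cal B}_\uD(K,\gamma[0,t])$ grows at twice the mass of Brownian bubbles at $e^{ix}$ that meet $g_tK$ \cite{LW}. That mass is the limit on the diagonal of $\pi$ times the difference between the excursion kernels of $\uD$ and $\uD\setminus g_tK$. Subtract the same quantity for $G\gamma$, with the time change. The kernels of the doubly connected domains cancel by conformal covariance, and there remains
\[
\lim_{z\to x}\left[\frac1{4\sin^2\frac{z-x}2}-\frac{\psi'(z)\psi'(x)}{4\sin^2\frac{\psi(z)-\psi(x)}2}\right]=-\frac{\sigma_t}6 .
\]
By (\ref{diff}), ${\cal M}_\tau=e^{c(\Lambda_U-\Lambda_C)}$, which proves (\ref{palm}).

\medskip
{\bf The sphere.} By \cite[Theorem A.1]{MWW}, the ensembles in simply connected domains exhausting $\C$ can be coupled with $Q_\hC$ as follows. With probability tending to $1$, they agree on any given bounded set up to a conformal map tending to the identity.

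Apply (\ref{palm}) to $C=R\uD$. Take $F$ bounded and continuous, with the Carath\'eodory topology for $U$. Let it vanish unless $U$ contains a fixed neighborhood of $K$ and lies in a fixed disc. The number of such holes has uniformly exponential tails, since logarithmic conformal radii form a renewal process. By (\ref{var}) and (\ref{koebe}), $\Lambda_U(G)$ is bounded and continuous in these $U$, and $\Lambda_{R\uD}(G)\to0$. Letting $R\to\infty$ gives (\ref{palm}) on $\hC$ for such $F$, hence for all $F$. \qed

\section{Holes near several points}\label{appB}

We prove Proposition \ref{propporo}. Let $d_n(z)$ be the minimum of $\rho$ and the distance from $z$ to the complement of its $n$th-generation hole, where generation $0$ is $C$. Put $\Pi_n=\prod_id_n(z_i)^{-1}$.

\begin{lemma}\label{lemgasket}
There is $\beta_0=\beta_0(\kappa)>0$ with the following property. For $C\ne\hC$ and at most $M$ points $z_i\in C$ at mutual distances at least $2\rho$, the quantity $Q_C[(\Pi_1/\Pi_0)^{\beta_0}]$ is bounded in terms of $\kappa$ and $M$ only.
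\end{lemma}

\begin{proof}
Let $\kappa\le4$. Each dyadic annulus around $z_i$ in $B(z_i,d_0(z_i))$ contains a soup loop that separates its two boundary circles, with a fixed positive probability. These events are independent, and each one puts the inner disc inside a hole. The claim follows.

Let $\kappa>4$. We run the branches towards $z_1,z_2,\ldots$ one after another, each from the point where it leaves the previous ones. Each $z_i$ has its own angle $\theta_i$. By target invariance \cite{Sh}, $\theta_i$ evolves as in (\ref{sde}) in the time $-\log\CR(z_i,\cdot)$, until it reaches $2\pi$.

Let ${\cal G}_t$ be the Green function of the unexplored set. While $z_i$ and $z_j$ lie in the component being explored, let $P_i,P_j$ be their Poisson kernels at the tip, normalized to $1$ at the current target. Then $\p\theta_i/\p x=P_i$, and Hadamard's formula gives
\begin{equation}\label{hadamard}
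d[\theta_i,\theta_j]=\kappa P_iP_j\,dt=-\kappa\,d{\cal G}_t(z_i,z_j).
\end{equation}
At other times the covariation does not increase. Once $\CR(z_i,\cdot)\le\rho$, Koebe's growth theorem gives ${\cal G}_t(z_i,z_j)\le\log2$.

For small $\beta_0$, the function $f(\theta)=E_\theta[e^{2\beta_0\tau}]\ge1$ is continuous on $[0,2\pi]$ and smooth on $[0,2\pi)$, with $f(2\pi)=1$; see \cite{SSW}. Let $s_i$ be the logarithmic conformal radius lost by $z_i$ since the first time that $\CR(z_i,\cdot)\le\rho$. Let ${\cal M}_i$ be the continuous process equal to $1$ before that time, and proportional to $e^{2\beta_0s_i}f(\theta_i)$ afterwards, stopped when $\theta_i=2\pi$. It is the stochastic exponential of a local martingale ${\cal L}_i$.

The process $\prod_i{\cal M}_i\exp(-\sum_{i<j}[{\cal L}_i,{\cal L}_j])$ is a positive local martingale. Also $d_0(z_i)/d_1(z_i)\le4e^{s_i}$ at the final time. By the Cauchy--Schwarz inequality, it suffices to bound $E\exp\sum_{i<j}[{\cal L}_i,{\cal L}_j]_\infty$.

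While ${\cal L}_i$ runs, $y_i=\log f(\theta_i)\ge0$ is a supermartingale with martingale part ${\cal L}_i$. Put $A_i^\ep=\int{\bf 1}_{y_i<\ep}\,d[{\cal L}_i]$. Apply It\^o's formula to the concave non-decreasing function $\ep^2-((\ep-y)^+)^2$. It shows that the expected increase of $A_i^\ep$ after any stopping time is at most $\ep^2$. Khasminskii's lemma then gives $E\exp(A_i^\ep/2\ep^2)\le2$. Taking $\ep>\max\log f$ also gives an exponential moment for $A_i=[{\cal L}_i]_\infty$.

Where both $y_i$ and $y_j$ are at least $\ep$, the ratio $f'/f$ is bounded and we use (\ref{hadamard}). Elsewhere we use the Kunita--Watanabe inequality. Together these give
\[
[{\cal L}_i,{\cal L}_j]_\infty\le L_\ep+\ep^{-1}(A_i^\ep+A_j^\ep)+\ep\,(A_i+A_j).
\]
For $\ep$ small in terms of $M$, H\"older's inequality completes the proof.
\end{proof}

{\bf Successive generations.} We claim that
\begin{equation}\label{gen}
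Q_C\big[\Pi_n^{\beta_0/2}\big]\le L^n\qquad(n\ge1).
\end{equation}
For $C\ne\hC$, this follows by applying the lemma in each hole.

On the sphere, fix a disc $\Omega$ containing all the $B(z_i,\rho)$, and let generation $0$ be the smallest hole containing $\Omega$. For an ensemble in $U\supset\Omega$, the probability that no hole contains $\Omega$ is $O(\CR(z_1,U)^{-\beta_0})$, by the lemma for one point. The Cauchy--Schwarz inequality and the lemma give
\[
Q_\hC\big[\Pi_1^{\beta_0/2}\big]\le L\,Q_\hC\Big[\sum_{U\supset\Omega}\CR(z_1,U)^{-\beta_0/2}\Big].
\]
This is finite, because the logarithmic radii form a stationary renewal process. Later generations are treated as before, so (\ref{gen}) holds. In all cases, the conformal radii at the $z_i$ are bounded by a constant from generation $1$ on.

\medskip
{\bf Separating the points.} Let $V$ be the first-generation hole of $0$ in $\uD$, and let $\xi=-\log\CR(0,V)>0$. The successive decrements of $\log\CR(z_i,\cdot)$ are independent copies of $\xi$. A fixed boundary point almost surely lies on no loop, so $P(z\in V)\to0$ as $|z|\to1$.

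Fix $\ep>0$. By the growth theorem there is $\ep'>0$ such that, once $\CR(z_i,\cdot)<\ep'$, the point $z_j$ stays with $z_i$ for one more generation with conditional probability at most $\ep$. The probability that $\CR(z_i,\cdot)\ge\ep'$ after $n$ generations is $O((Ee^{-s\xi})^n)$, for every $s>0$.

Let $n_*\ge1$ be the first generation at which all the $z_i$ lie in distinct holes. We have shown that $Q_C(n_*\ge n)$ decays faster than any exponential. By (\ref{gen}),
\begin{equation}\label{sep}
Q_C\big[\Pi_{n_*}^{\beta_0/4}\big]\le\sum_nL^{n/2}\,Q_C(n_*\ge n)^{1/2}\le L' .
\end{equation}

\medskip
{\bf Entering $N$.} After generation $n_*$ the points evolve independently. There is $q<1$ with $P(V\subset q\uD)>0$. This is clear for $\kappa\le4$. For $\kappa>4$ it holds because the outermost loop around $0$ misses the boundary with positive probability \cite{ASYZ}.

Call a generation good for $z_i$ if the corresponding copy of $V$ lies in $q\uD$. By the Schwarz lemma and the growth theorem, a bounded number of good generations produce a hole whose closure lies in $B(z_i,\rho)$. That hole is contained in $O_N$.

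The variable $\xi$ has an exponential moment, by the lemma. So the sum of the decrements up to the first good generation has a finite exponential moment of some order $\beta\le\beta_0/4$, which depends only on $\kappa$. The same order works for a bounded number of such blocks. Thus, conditionally on generation $n_*$, the events $\dist(z_i,O_N^c)\le r$ are independent, with probabilities at most $L(r/d_{n_*}(z_i))^\beta$. Multiplying and using (\ref{sep}) proves Proposition \ref{propporo}. \qed

\section{Continuity in the complex structure}\label{appC}

We prove Proposition \ref{propcont}. By (\ref{cocycle}) we may assume $G=\id$, with the dilatations supported in a closed Jordan domain $K\subset C$.

{\bf The anomaly.} Let $C\ne\hC$, and take a Jordan domain $N'\supset K$ with closure in $C$. By (\ref{var}) and (\ref{koebe}), $\Lambda_{N'}(G_n)\to0$. It remains to treat the mass in (\ref{diff}).

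Map $G_n\tilde C$ onto $\uD$ by normalized Riemann maps. The images of $K$, of $\p N'$ and of the bounded components of $C^c$ converge uniformly. Almost every Brownian loop that meets a non-degenerate continuum also meets all its small uniform perturbations, since it encircles the hitting point at arbitrarily small scales. Loops in $\uD$ of diameter bounded below have finite mass. So dominated convergence applies, and $\Lambda_C(G_n)\to0$.

{\bf Simply connected regions and holes.} On the sphere, $G_n\to\id$ uniformly and there is nothing to prove. Otherwise we use the following compactness property. Quasiconformal self-maps of a domain bounded by circles, with dilatations tending to $0$, have subsequences that converge uniformly to conformal automorphisms. In the case of the disc we require them to fix a point. Since automorphisms preserve $Q_C$, the images of $Q_C$ under such maps converge weakly to $Q_C$.

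For simply connected $C$, the measure $G_n^*Q$ is such an image, under $G_n^{-1}$ composed with a normalized conformal map $C\to G_nC$. The same argument applies in each hole, whose Riemann map extends continuously to the boundary. Only finitely many maximal holes exceed a given diameter, so the last assertion of the proposition follows.

{\bf Multiply connected regions.} The reduced Teichm\"uller space of $C$ is a finite-dimensional manifold. The projection of dilatations onto it is smooth, and its cotangent vectors are holomorphic quadratic differentials on $C$ \cite{E}. Fix $z_0\in N$ and a small $r>0$. No non-zero differential vanishes on $B(z_0,r)$, so the dilatations supported in this disc project submersively.

Hence, for large $n$, there are deformations $H_n\to\id$, with dilatations supported in $\overline{B(z_0,r)}$ and tending to $0$, such that $H_nC$ and $G_nC$ are conformally equivalent. So $G_n^*Q$ is the image of $H_n^*Q$ under a self-map of $C$ whose dilatation tends to $0$.

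On the event $B(z_0,2r)\subset O_N$, the measures $H_n^*Q$ converge weakly to $Q_C$. Indeed, the density in Proposition \ref{propsurg} tends to $1$ uniformly, and the fillings of the holes converge. By Proposition \ref{propporo}, the complementary event has mass $O(r^\beta)$ under both measures, for large $n$. We apply the compactness property and then let $r\to0$. This gives $G_n^*Q\to Q_C$. \qed

\end{document}
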